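# Equivalence of Tensors over ℤ and ℚ via Geodesic Convexity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that equivalence of tensors under $\mathsf{GL}_n(\mathbb Z)$ or $\mathsf{GL}_n(\mathbb Q)$ can be decided in exponential space, and in polynomial space when the format is fixed. The same bounds hold for deciding whether a coset of a linear algebraic group has an integral or rational point. This includes the orbit problem for arithmetic groups. Decidability goes back to Grunewald–Segal and Sarkisyan, but to our knowledge no general complexity bound was known.

We also bound the size of the smallest solution. For integral points on cosets the bound is triply exponential, and we prove that this is unavoidable. The method is to join the two inputs by a geodesic through minimizers of a geodesically convex function.

# 1 Introduction

Many classification problems ask whether two objects differ by an integral or rational change of basis. Examples are equivalence of forms, isomorphism of rings and algebras, and isomorphism of nilpotent groups. Over a finite field one can try every basis, and over $\mathbb R$ or $\mathbb C$ one can eliminate quantifiers. Over $\mathbb Z$ and $\mathbb Q$ these are Diophantine problems, and neither method applies.

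We obtain explicit bounds for these problems. Our starting point is the work of Allen-Zhu, Garg, Li, Oliveira and Wigderson [1] on the left-right action over $\mathbb C$. They move both inputs to near-minimizers of a geodesically convex function, bound the condition number of the move, and use integrality to turn estimates into exact statements. We apply this plan to arithmetic equivalence, using convexity at the real place and at each prime.

Section 1.1 states the problem and reviews earlier work. Sections 1.2–1.4 give our results, and Section 2 outlines the proofs.

## 1.1 The orbit problem over ℤ and ℚ

A *tensor space of order at most $k$* is a space $(\mathbb Q^n)^{\otimes a}\otimes(\mathbb Q^{n*})^{\otimes b}$ with $a+b\le k$. Let $V$ be a direct sum of such spaces, of dimension $m$, and let $R\in\{\mathbb Z,\mathbb Q\}$.

**Orbit problem.** Given subspaces $W,W'\subseteq V$, is there $\gamma\in\mathsf{GL}_n(R)$ with $\gamma W=W'$?

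We put $\sigma=n+m+k$, and let $H\ge2$ bound all numerators and denominators in the given bases.

A tensor $v$ is encoded by the line through $(v,1)$ in $V\oplus\mathbb Q$. A product of general linear groups is encoded by adding the projections onto its blocks as extra tensors. So the problem contains tensor isomorphism, algebra isomorphism and equivalence of forms of any fixed degree.

**Decidability.** Grunewald and Segal [7] proved in 1980 that the integral problem is decidable, without a running time. Decidability of cubic form equivalence over $\mathbb Q$ [2] is often listed as open in complexity theory. It follows, however, from a theorem of Sarkisyan [20] together with the Hasse principle for simply connected groups. We do not claim decidability as new.

**Quantitative results.** For quadratic forms, Siegel [22] bounded the smallest equivalence, and Li and Margulis [13] obtained polynomial bounds in dimension at least three. For integral tensors, quantum algorithms are known for the formats $2\times2\times2$ [6] and $2\times3\times3$ [8].

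The closest general results are in reduction theory. Borel and Harish-Chandra [4] used self-adjoint stabilizers to bound integral points of a closed orbit on a Siegel set. Daw and Orr [5] made that bound polynomial for a fixed conjugacy class of reductive stabilizers. Mohammadi, Salehi Golsefidy and Thilmany [15] bounded diameters of arithmetic quotients for groups whose radical is unipotent. The constants in [5, 15] depend on the group or the dimension in an unspecified way. Our bounds are uniform in the dimension, allow arbitrary stabilizers, and cover $\mathbb Q$.

## 1.2 Peak reduction and the algorithm

Our main structural result says that equivalent inputs are joined by a chain that never becomes large. Below, $C=2^{\sigma^{O(1)}}$.

**Theorem M1** (informal). *If $W$ and $W'$ are equivalent over $R$, then one can pass from $W$ to $W'$ by matrices in $\mathsf{GL}_n(R)$ of height at most $H^C$, through subspaces of height at most $H^C$.*

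Equivalence therefore becomes connectivity in a finite graph.

**Theorem M2** (informal). *The orbit problem over $\mathbb Z$ or $\mathbb Q$ can be solved in time $H^C$, or in space $(C\log H)^{O(1)}$. If it has a solution, it has one whose entries have at most $H^C$ bits.*

In particular, tensor isomorphism and cubic form equivalence over $\mathbb Z$ and $\mathbb Q$ are in EXPSPACE. For each fixed format they are in PSPACE and can be solved in time polynomial in $H$.

## 1.3 Points on cosets, and sharpness

The orbit problem of [7] concerns an arbitrary algebraic group $G$ acting on vectors. The elements of $G$ sending one vector to another form a coset of a subgroup, so the next theorem covers that problem.

**Theorem M3** (informal). *The same bounds hold for integral and rational points on a coset of an algebraic subgroup of $\mathsf{GL}_n$, given by equations of bounded degree. Over $\mathbb Z$, the bound on the smallest solution is sharp up to the polynomial in the top exponent.*

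## 1.4 Side result: nilpotent groups

Grunewald and Segal used their algorithm to decide isomorphism of finitely generated nilpotent groups. We show that for torsion-free groups, given by Mal'cev bases of unitriangular matrices, this problem is in EXPSPACE (Corollary 9.1).

## 1.5 Open problems

1. Our lower bound concerns the size of solutions, not the cost of deciding existence. Is the orbit problem in PSPACE when the dimension grows?
2. Is it in BQP for every fixed format?
3. Over $\mathbb Q$, is there always a solution with only $C\log H$ bits?

# 2 Techniques and proof overview

## 2.1 Following a geodesic

Suppose $\gamma W=W'$. Choose an inner product on $\mathbb R^n$ adapted to $W$ and another adapted to $W'$, and pull the second back by $\gamma$. Join them by a geodesic. At each point of the geodesic, write $W$ in a reduced basis of $\mathbb Z^n$. The basis changes by small steps, and the chain begins near $W$ and ends near $W'$. This generalizes Gauss's cycle of reduced binary forms. Stoll and Cremona [23] also reduce forms by means of a minimizing inner product.

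Convexity bounds the *norm* of a tensor along the geodesic. It does not bound the *coordinates*, since the lattice can acquire very short vectors. Exact minimality removes this difficulty. We use a Kempf–Ness function [10] at whose minimizers our tensor is dual to a combination of integral covectors of bounded norm. These covectors take integer values, so they vanish on very short lattice vectors. The tensor is then orthogonal to all such vectors, and this bounds its coordinates (Sections 4 and 6). This step is a uniform version of the argument in [4, 5].

## 2.2 Stabilizers that are not reductive

The minimizers come from a reductive group fixing $W$. We construct a Levi subgroup $L$ of the stabilizer by linear algebra, and use the unipotent radical to normalize $\gamma$. After that, an $L$-fixed tensor has only finitely many possible images. Their heights are bounded by quantifier elimination (Section 5).

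## 2.3 Denominators

Over $\mathbb Q$ the lattice must move as well. At each prime, integrality of a tensor is a convex condition on the elementary divisors, so we again follow a segment. A step at the prime $p$ has height about $p$, so large primes must be removed first. We do this with strong approximation and Minkowski's theorem (Section 7).

# 3 Preliminaries

## 3.1 Small quantities

A positive number is *small* if it is at most $H^{2^{\sigma^c}}$. Here $c$ is an absolute constant, which is increased finitely many times in the course of the paper.

A rational number is small if its numerator and denominator are small in absolute value. A rational matrix or tensor is small if its entries are, and a subspace is small if it has a small basis. A real matrix is *bounded* if its entries have small absolute value.

A product of $2^{\sigma^{O(1)}}$ small numbers is small. By Cramer's rule, a solvable linear system of size $2^{\sigma^{O(1)}}$ with small coefficients has a small solution. Each such operation multiplies bit length by $2^{\sigma^{O(1)}}$, so $\sigma^{O(1)}$ rounds of them preserve smallness.

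Call a subset of $\mathbb R^s$ *definable* if it is given by a first-order formula with:

- $O(1)$ quantifier blocks;
- $\sigma^{O(1)}$ variables and polynomials, of degree $\sigma^{O(1)}$;
- small integer coefficients.

A complex variable counts as two real variables.

**Fact 3.1** (quantifier elimination and sampling [3, Chapters 13–14]). *Every connected component of a definable set contains a point whose coordinates are roots of nonzero integer polynomials with small coefficients and degree $2^{\sigma^{O(1)}}$. Such points can be computed in time $2^{\sigma^{O(1)}}(\log H)^{O(1)}$.*

Thus a nonempty definable set contains a bounded point, and the rational points of a *finite* definable set are small.

## 3.2 Algebraic groups

**Fact 3.2** (Mostow [16]).

*(a) In characteristic zero, a connected linear algebraic group is a semidirect product $L\ltimes U$ of a reductive group and its unipotent radical. Every reductive subgroup is conjugate by $U$ into $L$.*

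*(b) If $L\subseteq\mathsf{GL}_n$ is reductive and defined over $\mathbb R$, its real Lie algebra is closed under adjoints for some inner product on $\mathbb R^n$.*

## 3.3 Metrics and geodesics

A *metric* is an inner product $x$ on $\mathbb R^n$, identified with its Gram matrix. It induces inner products on tensor spaces, their direct sums and their exterior powers.

Given metrics $x_0,x_1$, choose a basis that is orthonormal for $x_0$ and orthogonal for $x_1$, with squared $x_1$-lengths $e^{\lambda_i}$. The *geodesic* $x_t$ keeps this basis orthogonal and gives it squared lengths $e^{t\lambda_i}$. For any nonzero tensor $z$, the function $\|z\|_{x_t}^2$ is a positive combination of exponentials in $t$. Hence:

**Fact 3.3.** *The function $\log\|z\|_x$ is convex along geodesics.*

# 4 Reduced bases

Let $\Lambda\subset\mathbb Q^n$ be a lattice of full rank. We identify a basis $\beta$ with the matrix having columns $\beta_1,\dots,\beta_n$. Write its Gram–Schmidt decomposition for a metric $x$ as $\beta_j=\beta_j^*+\sum_{i<j}\mu_{ij}\beta_i^*$.

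Call $\beta$ *reduced for $(\Lambda,x)$* if all $|\mu_{ij}|\le1$ and $\|\beta_{j+1}^*\|\ge\frac12\|\beta_j^*\|$. An LLL basis [12] satisfies these inequalities strictly. So every metric has a neighborhood on which one basis stays reduced.

For a direct sum $Y$ of tensor spaces, $Y(\Lambda)$ is the lattice spanned by tensor products of vectors of $\Lambda$ and its dual. The coordinates of $y\in Y$ in the basis induced by $\beta$ are the entries of $\beta^{-1}y$.

**Lemma 4.1.** *Let $Y$ have dimension $M$ and order at most $\kappa$, and let $\beta$ be reduced for $(\Lambda,x)$. Suppose $y\in Y\otimes\mathbb R$ is orthogonal to every vector of $Y(\Lambda)$ of norm less than $\varepsilon$. Then the entries of $\beta^{-1}y$ have absolute value at most $M\,16^{n\kappa}\|y\|_x/\varepsilon$.*

The next lemma is a quantitative form of the Siegel property (cf. [17]).

**Lemma 4.2.**

*(a) Let $\beta,\beta'$ be reduced for $(\Lambda,x)$ and $(\Lambda',x)$. If $\ell\Lambda\subseteq\Lambda'$ and $\ell\Lambda'\subseteq\Lambda$ for a small integer $\ell$, then $\beta^{-1}\beta'$ is small.*

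*(b) If $x$ and $x^{-1}$ are bounded, every reduced basis for $(\mathbb Z^n,x)$ is small.*

Part (a) needs no assumption on $x$. Both lemmas are proved in Appendix A.

# 5 Removing the unipotent radical

From now on $Y=\mathrm{End}(V)$, a direct sum of tensor spaces of order at most $2k$.

**Proposition 5.1.** *Let $\gamma\in\mathsf{GL}_n(R)$ satisfy $\gamma W=W'$. There are a connected reductive $\mathbb Q$-group $L$ that stabilizes $W$ and has a small Lie algebra, and a matrix $u\in\mathsf{GL}_n(R)$ that stabilizes $W'$, such that $\gamma_1=u\gamma$ has the following properties.*

*(a) The set $\gamma_1L(\mathbb C)$ is a connected component of a definable set.*

*(b) The matrix $\gamma_1$ sends every small $L$-fixed element of $Y$ or $Y^*$ to a small element.*

*(c) If $R=\mathbb Z$, then $u$ is a product of small matrices in $\mathsf{GL}_n(\mathbb Z)$, each stabilizing $W'$.*

The proof is in Appendix B.

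# 6 Walking along geodesics

A *chain* for $\gamma$ is a factorization $\gamma=\delta_r\cdots\delta_1$ in which every matrix $\delta_i$ and every subspace $\delta_i\cdots\delta_1W$ is small. Its length is unrestricted.

**Proposition 6.1.** *Let $L$ and $\gamma$ satisfy the conclusions of Proposition 5.1, with $\gamma$ in the role of $\gamma_1$. Suppose $\gamma\in\mathsf{GL}_n(\mathbb Z_p)$ for all primes $p$ above a small bound. Then $\gamma$ has a chain in $\mathsf{GL}_n(\mathbb Q)$. If $\gamma\in\mathsf{GL}_n(\mathbb Z)$, it has a chain in $\mathsf{GL}_n(\mathbb Z)$.*

The proof is in Appendix C.

# 7 Removing large primes

**Proposition 7.1.** *Let $L$ and $\gamma_1$ be as in Proposition 5.1, with $R=\mathbb Q$. There is $l\in L(\mathbb Q)$ such that $\gamma_1l\in\mathsf{GL}_n(\mathbb Z_p)$ for all primes $p$ above a small bound.*

The proof is in Appendix D. We can now state peak reduction in full.

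**Theorem M1.** *Every $\gamma\in\mathsf{GL}_n(\mathbb Z)$ with $\gamma W=W'$ has a chain in $\mathsf{GL}_n(\mathbb Z)$. If $W,W'$ are equivalent over $\mathbb Q$, then some $\gamma\in\mathsf{GL}_n(\mathbb Q)$ with $\gamma W=W'$ has a chain.*

*Proof.* Over $\mathbb Z$, write $\gamma=u^{-1}\gamma_1$. Proposition 6.1 gives a chain for $\gamma_1$. Append the factors of $u^{-1}$ supplied by Proposition 5.1(c), which stabilize $W'$.

Over $\mathbb Q$, replace $\gamma_1$ by the matrix $\gamma_1l$ of Proposition 7.1. This preserves properties (a) and (b), so Proposition 6.1 applies. □

# 8 Final algorithm for the orbit problem

Fix a small integer $B$ that bounds all numerators and denominators in the chains of Theorem M1. We take it large enough to cover the inverses of the factors and the reduced echelon bases of the subspaces.

> **Algorithm 1** Deciding equivalence over $R$
>
> 1. The vertices are the subspaces of $V$ whose reduced echelon basis has numerators and denominators at most $B$.
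> 2. Join vertices $A$ and $\delta A$ whenever $\delta\in\mathsf{GL}_n(R)$ and both $\delta$ and $\delta^{-1}$ have numerators and denominators at most $B$.
> 3. Return **Yes** if $W$ and $W'$ are connected, and **No** otherwise.

**Theorem M2.** *There is $C=2^{\sigma^{O(1)}}$ such that the following hold.*

*(a) Algorithm 1 solves the orbit problem. It can be run in time $H^C$, or in space $(C\log H)^{O(1)}$.*

*(b) If there is a solution, there is one whose entries have at most $H^C$ bits.*

*(c) Over $\mathbb Z$, parts (a) and (b) remain true when $\gamma$ must lie in a given residue class modulo a small integer $N$.*

*(d) The stabilizer of $W$ in $\mathsf{GL}_n(\mathbb Z)$ is generated by at most $H^C$ matrices whose entries have at most $H^C$ bits.*

*Proof.* A path gives an equivalence, and Theorem M1 gives the converse. The graph has $B^{\sigma^{O(1)}}$ vertices and edges, each described by $\sigma^{O(1)}\log B$ bits. Breadth-first search gives the time bound, and Savitch's theorem gives the space bound. Multiplying the matrices along a simple path proves (b).

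For (c), pair each vertex with an element of $\mathsf{GL}_n(\mathbb Z/N)$ that records the product so far. This is complete because *every* integral solution has a chain.

For the same reason, every element of the stabilizer is the product along a closed walk at $W$. Choose a spanning tree of the component of $W$. The closed walks that use one edge outside the tree generate all others, which proves (d). □

# 9 Cosets, sharpness and nilpotent groups

**Theorem M3.** *Let $n\ge2$, and let $T\subseteq\mathsf{GL}_n$ be defined by linearly independent integer polynomials of degree at most $d$, with coefficients bounded by $H$. Suppose $T(\mathbb C)$ is empty or a coset of an algebraic subgroup. Put $C=2^{n^{O(d)}}$.*

*(a) Whether $T$ meets $\mathsf{GL}_n(R)$ can be decided in time $H^C$, or in space $(C\log H)^{O(1)}$. If it does, it contains such a point with entries of at most $H^C$ bits.*

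*(b) For each $t\ge1$ there is such a $T$, with $n=2t+4$, $d=2$ and $H=5$, that has integral points, each having an entry of at least $5^{2^{t-1}}$ bits.*

*(c) For infinitely many $H$ there are equivalent integral binary quadratic forms, with coefficients bounded by $H$, such that every integral equivalence has an entry of at least $\sqrt{H/5}$ bits.*

So neither the dependence on $n$ nor the dependence on $H$ can be lowered by an exponential.

**Corollary 9.1.** *Isomorphism of finitely generated torsion-free nilpotent groups, given by Mal'cev bases of unitriangular integer matrices, is in EXPSPACE. For matrices of fixed size it is in PSPACE.*

Both results are proved in Appendix E.

# Appendix

# A Missing Proofs for Section 4

*Proof of Lemma 4.1.* The unitriangular matrix $\mu$ and its inverse have entries of absolute value at most $2^n$. Also $\|\beta_i^*\|\le2^n\|\beta_j^*\|$ for $i\le j$. Therefore $\beta_j^*$ is a combination, with coefficients at most $2^n$, of the vectors $\beta_i$ with $i\le j$, and each of these has norm at most $8^n\|\beta_j^*\|$. The same holds for the dual bases, with the order of the indices reversed.

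Tensor products give an orthogonal basis $(b_I)$ of $Y\otimes\mathbb R$. Each $b_I$ is a combination, with coefficients at most $2^{n\kappa}$, of basis vectors of $Y(\Lambda)$ of norm at most $8^{n\kappa}\|b_I\|$.

Write $y=\sum c_Ib_I$. If $8^{n\kappa}\|b_I\|<\varepsilon$, then $y\perp b_I$ and $c_I=0$. Otherwise
$$|c_I|\le\|y\|/\|b_I\|\le8^{n\kappa}\|y\|/\varepsilon.$$
Converting to the lattice basis costs a factor of at most $M2^{n\kappa}$. □

*Proof of Lemma 4.2.* We use one observation. If $\beta$ is reduced, a lattice vector outside $\mathrm{span}(\beta_1,\dots,\beta_{j-1})$ has norm at least
$$\min_{i\ge j}\|\beta_i^*\|\ge2^{-n}\|\beta_j^*\|.$$

(a) Apply the observation to $\beta'$ and use $\ell\Lambda\subseteq\Lambda'$. Every vector of $\Lambda$ of norm less than $2^{-n}\|\beta_j'^*\|/\ell$ is then orthogonal to $\beta_j'^*$. By Lemma 4.1, $\beta^{-1}\beta_j'^*$ has entries at most $n32^n\ell$. Hence $\beta^{-1}\beta'$ has entries at most $n^232^n\ell$. Its denominators divide $\ell$.

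(b) Some standard basis vector lies outside $\mathrm{span}(\beta_1,\dots,\beta_{j-1})$. So every $\|\beta_j^*\|_x$ is small, and hence so is every $\|\beta_j\|_x$. Since $x^{-1}$ is bounded, the integer matrix $\beta$ is small. □

# B Missing Proofs for Section 5

Let $S\subseteq\mathsf{GL}_n$ be the stabilizer of $W$, and let $U$ be the unipotent radical of $S^\circ$. The Lie algebra $\mathfrak s$ is given by small linear equations, so it is small.

The Lie algebra $\mathfrak u$ of $U$ is the kernel of the trace form on $\mathfrak s$. Indeed, the form vanishes on $\mathfrak u\times\mathfrak s$, and it is nondegenerate on a Levi subalgebra by Fact 3.2(b). So $\mathfrak u$ is small.

Define a small flag by $F_0=\mathbb Q^n$ and $F_{i+1}=\mathfrak uF_i$, so that $F_n=0$. Put
$$\mathfrak p_j=\{\xi:\ \xi F_i\subseteq F_{i+j}\text{ for all }i\},\qquad P_j=1+\mathfrak p_j\quad(j\ge1).$$
Then $\mathfrak s\subseteq\mathfrak p_0$, $\mathfrak u\subseteq\mathfrak p_1$ and $\mathfrak p_n=0$.

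A *grading* is an element $h\in\mathfrak p_0$ that acts as the scalar $i$ on each $F_i/F_{i+1}$. It amounts to a splitting of the flag, so $P_1$ acts simply transitively on gradings by conjugation. Write $Z(h)$ and $\mathfrak z(h)$ for its centralizers in the group and the Lie algebra. Decomposing under $\mathrm{ad}\,h$ shows that, for $\xi\in\mathfrak p_0$,
$$[h,\xi]\in\mathfrak p_j\iff\xi\in\mathfrak z(h)+\mathfrak p_j. \tag{B.1}$$

## B.1 A small Levi subgroup

**Lemma B.1.** *There is a small grading $h$ with $\mathfrak s=(\mathfrak s\cap\mathfrak z(h))\oplus\mathfrak u$.*

*Proof.* For $j=1,\dots,n$ we construct a small grading $h$ and small elements $\xi_i\in\mathfrak s$ lifting a basis of $\mathfrak s/\mathfrak u$, with all $[h,\xi_i]\in\mathfrak p_j$. For $j=1$ any small choice works.

To pass from $j$ to $j+1$, consider the linear system
$$[h,\xi_i]+[\eta,\xi_i]+[h,\upsilon_i]\in\mathfrak p_{j+1}\quad\text{for all }i,$$
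in unknowns $\eta\in\mathfrak p_j$ and $\upsilon_i\in\mathfrak u\cap\mathfrak p_j$. Since $[\eta,\upsilon_i]\in\mathfrak p_{j+1}$, any solution gives the next data $h+\eta$ and $\xi_i+\upsilon_i$.

The system is solvable. By (B.1), the Lie algebra of $S\cap Z(h)P_j$ maps onto $\mathfrak s/\mathfrak u$. So does the Lie algebra of a Levi subgroup $L_j$ of its identity component. Fact 3.2(a), applied to $Z(h)\ltimes P_j$, shows that $L_j$ centralizes a $P_j$-conjugate of $h$. This conjugate has the form $h+\eta$ with $\eta\in\mathfrak p_j$.

Choose lifts $\xi_i+\upsilon_i\in\mathrm{Lie}(L_j)$. Then
$$\upsilon_i\in\mathfrak u\cap(\mathfrak z(h)+\mathfrak p_j)=\mathfrak u\cap\mathfrak p_j,$$
and these elements solve the system. There are fewer than $n$ rounds, so rational solutions can be kept small. At $j=n$ the $\xi_i$ commute with $h$. □

Put $L=(S\cap Z(h))^\circ$. It maps isomorphically onto $S^\circ/U$. So it is reductive, has a small Lie algebra, and satisfies $S^\circ=UL$.

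## B.2 Proof of Proposition 5.1

Primes denote the objects attached to $W'$. The flag is canonical, so $\gamma h\gamma^{-1}$ is a grading of $F'$. We choose $u$ so that $h'=u\gamma h(u\gamma)^{-1}$ is small.

**The rational case.** Fix a small grading $h_*$ of $F'$. Choose a small subspace $\mathfrak c\subseteq\mathfrak p_1'$ such that
$$\mathfrak p_j'=(\mathfrak u'\cap\mathfrak p_j')\oplus(\mathfrak c\cap\mathfrak p_j')\quad\text{for all }j\ge1.$$
The map $(\upsilon,c)\mapsto e^\upsilon e^c$ is triangular for the filtration. It is therefore a bijection $\mathfrak u'\times\mathfrak c\to P_1'$ over every field containing $\mathbb Q$. So each $U'$-orbit of gradings meets the slice
$$\mathcal C=\{e^ch_*e^{-c}:c\in\mathfrak c\}$$
exactly once. Choose $u_0\in U'(\mathbb Q)$ that moves $\gamma h\gamma^{-1}$ to a point $h_0\in\mathcal C$.

The group $S$ is a finite union of sets $UsL$, and $L$ centralizes $h$. Hence
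$$\{ghg^{-1}:\ g\in\mathsf{GL}_n(\mathbb C),\ gW=W'\}$$
is a finite union of $U'(\mathbb C)$-orbits. Its intersection with $\mathcal C(\mathbb C)$ is finite and definable. By Fact 3.1, the rational point $h_0$ is small. For $R=\mathbb Q$, take $u=u_0$.

**The integral case.** Choose a small basis $\zeta_1,\dots,\zeta_s$ of $\mathfrak u'$ adapted to the filtration $\mathfrak u'\cap\mathfrak p_j'$, so that each tail spans an ideal. Scale it by a small integer so that every $e^{\zeta_i}$ is integral. Reducing one coordinate at a time by right multiplication gives
$$u_0=e^{t_1\zeta_1}\cdots e^{t_s\zeta_s}\,u,\qquad t_i\in[0,1),\quad u\in\langle e^{\zeta_1},\dots,e^{\zeta_s}\rangle.$$
This $u$ satisfies (c). The matrix $h'$ is conjugate to $h_0$ by a bounded matrix with bounded inverse, so it is bounded. It is also conjugate to $h$ by $u\gamma\in\mathsf{GL}_n(\mathbb Z)$, so its denominators are small. Thus $h'$ is small.

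**Conclusion.** In both cases the set
$$T_h=\{g\in\mathsf{GL}_n(\mathbb C):\ gW=W',\ ghg^{-1}=h'\}$$
is definable. It equals $\gamma_1(S\cap Z(h))(\mathbb C)$, a finite union of cosets of $L(\mathbb C)$. This proves (a).

If $z$ is small and fixed by $L$, then $T_hz$ is finite and definable. Its rational point $\gamma_1z$ is therefore small, which proves (b). □

# C Missing Proofs for Section 6

## C.1 Balanced metrics

Choose small integral bases $y_1,\dots,y_a$ of $Y^L$ and $\varphi_1,\dots,\varphi_a$ of $(Y^*)^L$. Because $L$ is reductive, the pairing between these spaces is perfect.

For the same reason $W$ has an $L$-stable complement. So the linear conditions $\pi\in Y^L$, $\pi V\subseteq W$ and $\pi|_W=\mathrm{id}$ have a solution, and hence a small solution $\pi$. By Proposition 5.1(b), the tensors $\gamma\pi$, $\gamma y_i$ and $\gamma\varphi_i$ are small.

Call a metric $x$ *balanced* if $y\mapsto\langle y,\cdot\rangle_x$ maps the real span of the $y_i$ onto the real span of the $\varphi_i$.

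**Claim C.1.** *Balanced metrics exist, and the geodesic between two of them consists of balanced metrics.*

*Proof.* Take the metric of Fact 3.2(b). If $\mathrm{Lie}(L)$ annihilates $y$, then it also annihilates $\langle y,\cdot\rangle_x$, since it is closed under adjoints. So this metric is balanced.

Now define
$$f(x)=\log\|y_1\wedge\dots\wedge y_a\|_x+\log\|\varphi_1\wedge\dots\wedge\varphi_a\|_x.$$
Cauchy–Schwarz gives $f(x)\ge\log|\det(\varphi_i(y_j))|$, with equality exactly when $x$ is balanced. Thus the balanced metrics are the minimizers of $f$. By Fact 3.3, $f$ is geodesically convex. □

The pairs $(x,x^{-1})$ with $x$ balanced form a definable set. Fact 3.1 gives a balanced metric $x_0$ such that $x_0$ and $x_0^{-1}$ are bounded.

Likewise there is a metric $x'$, bounded and with bounded inverse, that is balanced for the tensors $\gamma y_i,\gamma\varphi_i$. Define $x_1$ by $\|z\|_{x_1}=\|\gamma z\|_{x'}$. Then $x_1$ is balanced. The norms of $\pi$ and all $\varphi_i$ are small at both $x_0$ and $x_1$.

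## C.2 Good pairs

Call $(\Lambda,x)$ *good* if:

- $x$ is balanced;
- the norms of $\pi$ and the $\varphi_i$ are at most a small number $\rho$;
- $\ell\pi\in Y(\Lambda)$ and all $\ell\varphi_i\in Y^*(\Lambda)$, for a small integer $\ell$.

**Claim C.2.** *If $\beta$ is reduced for a good pair, then $\beta^{-1}W$ is small.*

*Proof.* Let $z\in Y(\Lambda)$ have norm less than $1/(\ell\rho)$. Each $\ell\varphi_i(z)$ is an integer of absolute value less than one, so it is zero. By balance, $\langle\pi,\cdot\rangle_x$ is a combination of the $\varphi_i$. Hence $\pi\perp z$.

By Lemma 4.1, the entries of $\beta^{-1}\pi$ are at most $m^216^{2nk}\ell\rho^2$. Their denominators divide $\ell$. So $\beta^{-1}\pi$ is a small endomorphism of $V$, and its image is $\beta^{-1}W$. □

## C.3 Proof of Proposition 6.1

Put $\Lambda_0=\mathbb Z^n$ and $\Lambda_1=\gamma^{-1}\mathbb Z^n$. One small integer $\ell_0$ makes $\pi$ and all $\varphi_i$ integral for both lattices. We move from $(\Lambda_0,x_0)$ to $(\Lambda_1,x_1)$ through good pairs.

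**Moving the lattice.** By the elementary divisor theorem, there is a basis $b_i$ of $\Lambda_0$ such that the vectors $\big(\prod_pp^{a_{ip}}\big)b_i$ form a basis of $\Lambda_1$. By hypothesis, only small primes occur.

Treat these primes one at a time. At $p$, move the exponent vector from $0$ to $(a_{ip})_i$ by unit coordinate steps, staying within $\ell_\infty$-distance one of the straight segment.

The $p$-adic valuation of each nonzero coordinate of $\ell_0\pi$ or $\ell_0\varphi_i$ is an affine function of the exponent vector. Its linear part has $\ell_1$-norm at most $2k$. It is nonnegative at both ends of the segment, so it is at least $-2k$ along the walk. At every other prime, the current lattice agrees with $\Lambda_0$ or $\Lambda_1$.

Thus each lattice on the walk forms a good pair with $x_0$, with $\ell=\ell_0p^{2k}$. Choose a reduced basis for each pair. Consecutive lattices differ by index $p$, so the transitions are small by Lemma 4.2(a).

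**Moving the metric.** Let $x_t$ be the geodesic from $x_0$ to $x_1$. By Claim C.1 and Fact 3.3, every pair $(\Lambda_1,x_t)$ is good.

By compactness, $[0,1]$ splits into finitely many closed intervals, each with a basis that is reduced throughout it. Consecutive bases are reduced for a common metric, so Lemma 4.2(a) again gives small transitions. The same applies at $t=0$, where this stage meets the previous one.

**The chain.** Let $\beta^{(0)},\dots,\beta^{(r)}$ be all the bases, in order. The first is reduced for $(\mathbb Z^n,x_0)$, and $\gamma\beta^{(r)}$ is reduced for $(\mathbb Z^n,x')$. Both are small by Lemma 4.2(b). Hence
$$(\beta^{(0)})^{-1},\qquad(\beta^{(i)})^{-1}\beta^{(i-1)}\quad(1\le i\le r),\qquad\gamma\beta^{(r)}$$
are small matrices. Applied in this order, they have product $\gamma$. The intermediate subspaces are the $(\beta^{(i)})^{-1}W$, which are small by Claim C.2.

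If $\gamma\in\mathsf{GL}_n(\mathbb Z)$, the lattice never moves, and all factors lie in $\mathsf{GL}_n(\mathbb Z)$. □

# D Missing Proofs for Section 7

We use the following published results.

- **(I)** Let $O$ be the ring of integers of a $p$-adic field. Consider an $O$-lattice in a representation of a split reductive group with a chosen pinning. If it is the sum of its weight components and is stable under the divided powers of the root vectors for the simple roots and their negatives, then it is a representation of the split group scheme over $O$ [9, II.1.12, II.1.20].
- **(II)** For $p\ne2$, a homomorphism from a reductive $O$-group scheme to $\mathsf{GL}_n$ is a closed immersion if it is one on the generic fiber [19, Corollary 1.3].
- **(III)** A torsor over $\mathbb Z_p$ under a smooth affine group scheme with connected fibers has a $\mathbb Z_p$-point, by Lang's theorem and Hensel's lemma.
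- **(IV)** If a reductive $\mathbb Q$-group $L$ splits over a Galois field $E$, it has a central extension $\tilde L$ by a product of copies of $\mathrm{Res}_{E/\mathbb Q}\mathbb G_m$ whose derived group is simply connected [14, Proposition 3.1].
- **(V)** Let $G$ be semisimple and simply connected over $\mathbb Q$. Then $H^1(\mathbb Q,G)\to H^1(\mathbb R,G)$ is injective. Moreover, $G(\mathbb Q)$ is dense in the adeles away from a finite set of places, provided every $\mathbb Q$-simple factor is noncompact at some place of that set [18, Theorems 6.6 and 7.12].

## D.1 Good primes

**Lemma D.1.** *The group $L$ splits over a Galois field $E$ of degree at most $n!$ and small discriminant. There is a small integer $N$ such that, for each prime $p\nmid N$:*

*(a) $p$ is unramified in $E$;*

*(b) the Zariski closure $\mathcal L_p$ of $L$ in $\mathsf{GL}_n$ over $\mathbb Z_p$ is reductive;*

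*(c) $\gamma_1L(\mathbb Q_p)$ meets $\mathsf{GL}_n(\mathbb Z_p)$.*

*Proof.* Outside a hypersurface of degree $\sigma^{O(1)}$, an element $\xi\in\mathrm{Lie}(L)$ is regular semisimple and has the largest possible number of distinct eigenvalues. To obtain the hypersurface, use a coefficient of the characteristic polynomial of $\mathrm{ad}\,\xi$ and a minor of $(\mathrm{tr}\,\xi^{i+j})_{i,j}$. So there is a small integral $\xi$ with both properties.

Its eigenspaces are the weight spaces of the maximal torus centralizing it. The splitting field $E$ of its characteristic polynomial therefore splits $L$. This field has a basis of monomials of degree at most $n^2$ in the eigenvalues. Consequently its discriminant and the structure constants of this basis are small.

Linear algebra over $E$ gives the weight projections on $E^n$, and root vectors $e_i,f_i$ for the simple roots, normalized so that $[e_i,f_i]$ is the coroot. Over $\mathbb Q$ these are computations of size $n!\,\sigma^{O(1)}$, so the results have small denominators. Let $N$ be divisible by these denominators, by $2\cdot n!$ and by the discriminant. This gives (a).

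Let $O$ be the completion of the ring of integers of $E$ at a prime above $p\nmid N$. The lattice $O^n$ satisfies the hypotheses of (I), since $e_i^n=f_i^n=0$ and $p>n$. By (II), the closure of $L$ over $O$ is reductive. Closure commutes with flat base change, and reductivity descends. This proves (b).

By Proposition 5.1(a) and Fact 3.1, $\gamma_1L$ contains an algebraic point $g_0$ such that a small multiple of each entry of $g_0$ and $g_0^{-1}$ is an algebraic integer. Include these multipliers in $N$. Over a finite extension of $\mathbb Z_p$, the closure of $\gamma_1L$ is then $g_0\mathcal L_p$. So this closure is an $\mathcal L_p$-torsor, and (III) proves (c). □

Let $\Delta$ be the absolute discriminant of $E$, and put
$$B_0=\max\{2N,\ (2\cdot n!\sqrt\Delta)^{n!}\}.$$
This is small. Let $\Sigma$ be the set of primes at most $B_0$. It contains every prime dividing $N$. By Bertrand's postulate, it also contains a prime $p_0\nmid N$.

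## D.2 Tori

For a torus $D$, write $D(\mathbb Z_p)$ for the maximal compact subgroup of $D(\mathbb Q_p)$.

**Lemma D.2.** *Let $D$ be a $\mathbb Q$-torus split by $E$. Given $d_p\in D(\mathbb Q_p)$ for $p\notin\Sigma$, almost all equal to one, there is $d\in D(\mathbb Q)\cap D(\mathbb R)^\circ$ with $d\in d_pD(\mathbb Z_p)$ for all $p\notin\Sigma$.*

*Proof.* By taking products, we may assume that only one $d_p$ is nontrivial. Since $D$ is unramified at $p$, we have $d_p\in\chi(p)D(\mathbb Z_p)$ for a cocharacter $\chi$ defined over $\mathbb Q_p$.

Embed $E$ in $\overline{\mathbb Q}_p$ and put $E'=E\cap\mathbb Q_p$. Then $\chi$ is defined over $E'$, and the embedding determines a prime $\mathfrak q$ of $E'$ of norm $p$. Let $r=[E':\mathbb Q]$.

In the Minkowski embedding, every nonzero element of $\mathfrak q$ has sup-norm at least $p^{1/r}$. By Minkowski's second theorem, the product of the successive minima is at most $\sqrt\Delta\,p$. So the last minimum is at most $\sqrt\Delta\,p^{1/r}$, and the covering radius is at most $\tau=\frac r2\sqrt\Delta\,p^{1/r}$.

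Choose $\alpha\in\mathfrak q$ within $\tau$ of $(2\tau,\dots,2\tau)$. It is totally positive and has norm at most $(3\tau)^r\le B_0p$. Thus $(\alpha)=\mathfrak q\mathfrak a$, where $\mathfrak a$ is supported above $\Sigma$.

Take $d=\mathrm N_{E'/\mathbb Q}(\chi(\alpha))$. The homomorphism $\mathrm N_{E'/\mathbb Q}\circ\chi$ sends local units into maximal compact subgroups, and totally positive elements into $D(\mathbb R)^\circ$. On the factor $E'^{\times}_{\mathfrak q}=\mathbb Q_p^\times$ it equals $\chi$. So $d$ has the required properties. □

## D.3 Proof of Proposition 7.1

We use the standard reduction of class numbers to tori. For $p\notin\Sigma$, choose $l_p\in L(\mathbb Q_p)$ with $\gamma_1l_p\in\mathsf{GL}_n(\mathbb Z_p)$, taking $l_p=1$ for almost all $p$. It suffices to find $l\in L(\mathbb Q)$ that lies in $l_p\mathcal L_p(\mathbb Z_p)$ for all these primes.

Take $\tilde L$ from (IV), with derived group $G$, and let $\nu:\tilde L\to D=\tilde L/G$. Both $\tilde L$ and $D$ split over $E$. By Hilbert's Theorem 90, each $l_p$ lifts to some $\tilde l_p\in\tilde L(\mathbb Q_p)$. We lift $1$ to $1$.

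The groups $L$ and $\tilde L$ have the same adjoint group, and $p$ is unramified in $E$. So the hyperspecial point given by $\mathcal L_p$ also gives a reductive model of $\tilde L$ [24]. Its group $K_p$ of integral points maps into $\mathcal L_p(\mathbb Z_p)$, and $\nu(K_p)=D(\mathbb Z_p)$ by (III). For almost all $p$ these models come from one global integral model.

Apply Lemma D.2 with $d_p=\nu(\tilde l_p)$. The resulting $d$ lies in $D(\mathbb R)^\circ\subseteq\nu(\tilde L(\mathbb R))$. So the $G$-torsor $\nu^{-1}(d)$ has a real point. By (V) it has a rational point $\tilde l$.

Choose $k_p\in K_p$ with
$$s_p=\tilde l^{-1}\tilde l_pk_p\in G(\mathbb Q_p).$$
For almost all $p$ we can take $k_p=\tilde l$, which gives $s_p=1$.

The group $G$ is quasi-split at $p_0\in\Sigma$, so each of its simple factors is noncompact there. By strong approximation (V), some $s\in G(\mathbb Q)$ lies in $s_pK_p$ for every $p\notin\Sigma$. Then $\tilde ls\in\tilde l_pK_p$. Its image in $L(\mathbb Q)$ is the required $l$. □

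# E Missing Proofs for Section 9

## E.1 Proof of Theorem M3

(a) Let
$$V=\bigoplus_{j\le d}\ \bigoplus_{J\in[n]^j}(\mathbb Q^{n*})^{\otimes j},$$
so that $\sigma=n^{O(d)}$. Evaluate the summand $J$ on the columns of a matrix $X$ indexed by $J$. This maps $V$ onto the polynomials in $X$ of degree at most $d$. The map is equivariant for $(gf)(X)=f(g^{-1}X)$.

For $A\subseteq\mathsf{GL}_n(\mathbb C)$, let $W(A)$ consist of the tensors whose polynomials vanish on $A$. Then $gW(A)=W(gA)$.

First test whether $T(\mathbb C)$ is empty, using Fact 3.1. If it is not, write $T=g_0S$ with $S=T^{-1}T$. Every translate of $S$ is cut out in $\mathsf{GL}_n$ by polynomials of degree at most $d$. Therefore
$$gW(S)=W(T)\iff gS=T\iff g\in T.$$
Both subspaces are Galois-stable, hence rational. The orthogonal projection onto either one is the unique point of a definable set. By Fact 3.1, it is small and can be computed within the stated bounds. Now apply Theorem M2.

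(b) We use the equation $a^2-5^{2j+1}b^2=-1$ from Lagarias [11]. The solutions of $a^2-5c^2=-1$ are, up to signs, given by $a+c\sqrt5=(2+\sqrt5)^r$ with $r$ odd and positive. Here
$$c=\sum_{i\text{ odd}}\binom ri2^{r-i}5^{(i-1)/2}.$$
The term $i=1$ has 5-adic valuation $v_5(r)$. Every other term has valuation at least $v_5(r)-v_5(i)+(i-1)/2>v_5(r)$. Hence $5^j\mid c$ exactly when $5^j\mid r$. So the equation is solvable, and every solution has $|a|\ge2^{5^j}$.

Let $T$ consist of the block diagonal matrices with blocks
$$\begin{pmatrix}1&z_0\\0&1\end{pmatrix},\ \dots,\ \begin{pmatrix}1&z_t\\0&1\end{pmatrix},\ \begin{pmatrix}a&e\\b&a\end{pmatrix},$$
subject to
$$z_0=5,\qquad z_{i+1}=z_i^2,\qquad e=5z_tb,\qquad a^2-be=-1.$$
The first $t+1$ blocks are constant. The last ranges over a coset of a norm-one torus, so $T$ is a coset. Its integral points correspond to the solutions above with $j=2^{t-1}$.

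(c) Take $H=5^{2j+1}$ and the forms $\pm(X^2-HY^2)$. A solution of $a^2-Hb^2=-1$ gives the equivalence $\left(\begin{smallmatrix}a&Hb\\b&a\end{smallmatrix}\right)$. Conversely, the first column of any equivalence solves that equation. □

## E.2 Proof of Corollary 9.1

Let $b_1,\dots,b_n$ be a Mal'cev basis of a group $\Gamma$ of unitriangular $q\times q$ integer matrices, so $n\le q^2$. Here smallness refers to $\sigma=q^{O(1)}$.

The matrices $\log b_i$ form a basis of a rational Lie algebra. In this basis,
$$\Phi(e)=\log(b_1^{e_1}\cdots b_n^{e_n})$$
is a triangular polynomial map of degree less than $q$. Successive substitution computes its inverse $\Psi$, which has degree at most $q^n$ and small coefficients.

By Newton interpolation, the $\mathbb Z$-span $\Lambda$ of $\log\Gamma$ is generated by $\Phi(\{0,\dots,q\}^n)$. It is a lattice with a small basis. Make the same constructions for the second group $\Gamma'$, and reject if the ranks differ.

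By the Mal'cev correspondence [21, Chapter 6], isomorphisms $\Gamma\to\Gamma'$ correspond to Lie algebra isomorphisms that carry $\log\Gamma$ onto $\log\Gamma'$. Such a map carries $\Lambda$ onto $\Lambda'$. In lattice bases, it is therefore a matrix $\gamma\in\mathsf{GL}_n(\mathbb Z)$ that matches the two bracket tensors and satisfies
$$\Psi'(\gamma\log b_i)\in\mathbb Z^n,\qquad\Psi(\gamma^{-1}\log b_i')\in\mathbb Z^n\qquad\text{for all }i.$$
Conversely, any such $\gamma$ induces mutually inverse homomorphisms between the groups.

The displayed conditions depend only on $\gamma$ modulo a small common denominator of $\Psi$ and $\Psi'$, written in lattice coordinates. Run through the residue classes that satisfy them, and apply Theorem M2(c) to each. □
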